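# Quantization of the moduli spaces of $P$-bundles on an elliptic curve

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a complex simple group of adjoint type and $P$ a parabolic subgroup with Levi factor $L$. We write $\mathfrak g=\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u$, where $\mathfrak p=\mathfrak u^-\oplus\mathfrak l$. For an $L$-bundle $\xi$ on an elliptic curve $\mathcal E$, let $\mathcal M_\xi$ be the moduli space of $P$-bundles whose induced $L$-bundle is identified with $\xi$. If $H^0(\mathfrak u^-_\xi)=0$, then $\mathcal M_\xi$ is an affine space, and its coordinate ring is graded by the centre $Z$ of $L$.

In [1] Feigin and Odesskii defined a Hamiltonian structure on the moduli space of $P$-bundles and posed the problem of quantizing it. Their algebras $Q_{n,k}(\mathcal E,\tau)$ [3] solve the problem for certain parabolic subgroups in type $A$. Their algebras $Q_{n,\Delta}(\mathcal E,\tau)$ [1], [2], [4] solve it for Borel subgroups. As far as we know, the general case has remained open.

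In this paper we solve the problem for every $G$, every $P$ and every component of Harder–Narasimhan type. This means that the general $\xi$ is semistable and $\mathfrak u_\xi$ has positive slopes. The problem reduces to the case where $\xi$ is stable and the graded pieces $\mathfrak u_{l,\xi}$ have slopes $\mu(l)\geqslant0$. In this case we construct an explicit algebra $Q_{\mu,P}(\mathcal E,\tau)$ and prove (Theorem 2) that for **every** $\tau$, including points of finite order, its Hilbert function is
$$\prod_{l\ne0}(1-w^l)^{-\mu(l)\dim\mathfrak u_l}.$$
At $\tau=0$ the algebra is the coordinate ring of the moduli space, and the commutator gives the Hamiltonian structure of [1].

For a maximal parabolic subgroup we obtain connected graded algebras over $\mathbb C$. For all but countably many $\tau$ they are noetherian Artin–Schelter regular domains (Theorem 3). So Sklyanin algebras have analogues for all simple Lie algebras. For instance, $E_8$ gives an elliptic deformation of a weighted polynomial ring in $9k$ variables for each $k>0$ prime to $30$.

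The flatness comes from a general vanishing theorem for algebras of sheaves on the symmetric powers of $\mathcal E$ (Theorem 1). This theorem also applies to $Q_{n,\Delta}(\mathcal E,\tau)$ for root systems which are neither finite nor affine, a case left open in [2]. For every simply laced Kac–Moody root system, dominant $n$ and $\tau$ of infinite order we prove (Theorem 4) that the Hilbert function is
$$\prod_{\gamma\in\Delta^+}(1-w^\gamma)^{-n(\gamma)A_\gamma(1)},$$
where $A_\gamma$ is the Kac polynomial.

The Hilbert function of $Q_{n,1}$ was determined in [5], and that of $Q_{n,k}$ for $\tau$ of infinite order in [6]. Several ingredients of our construction are known. Shuffle products with an $R$-matrix are used in [11], and elliptic shuffle algebras are treated as sheaves in [15]. Bar complexes of shuffle algebras are studied on symmetric powers in [14]. The limit to an enveloping algebra in the Borel case is found in [4], [12]. The appearance of Hua's formula in rational shuffle algebras is known from [17], [18].

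The paper is arranged as follows.

In **§1** we build an elliptic $R$-matrix from $P$ and $\xi$ and define the algebra.

In **§2** we prove the vanishing theorem.

In **§3** and **§4** we study two limits at $\tau=0$. One bounds the size of the algebra from above and the other from below.

In **§5** we deduce the main results and give examples.

In **§6** we treat Kac–Moody root systems.

## §1. Algebra $Q_{\mu,P}(\mathcal E,\tau)$.

**1.1. Notations.** Let $\mathcal E=\mathbb C/\Gamma$, $\Gamma=\mathbb Z+\mathbb Z\eta$, and $\mathbf e(z)=\exp(2\pi\sqrt{-1}z)$. Let $\theta$ be the odd theta function with $\theta'(0)=1$. Put
$$\rho=\theta'/\theta,\qquad \phi(z,y)=\frac{\theta(z+y)}{\theta(z)\theta(y)}.$$
The flip of two tensor factors is denoted by $\mathsf P$.

Let $\delta_k$ be the simple roots, $e_k$ their root vectors, and $a_{jk}=2(\delta_j,\delta_k)/(\delta_j,\delta_j)$. Let $J$ be the set of vertices of the Dynkin diagram of $L$, and $I$ its complement. Elements of $I$ are called colours. The torus $Z=(\mathbb C^*)^I$ gives a grading $\mathfrak u=\bigoplus_{l\in\mathbb N^I}\mathfrak u_l$. The component $V_i$ containing $e_i$ is an irreducible $\mathfrak l$-module with lowest vector $e_i$. The space $V=\bigoplus_{i\in I}V_i$ generates $\mathfrak u$. We write $\mathfrak z$ for the Lie algebra of $Z$.

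We assume that $\xi$ is stable (for the general case see Remark 1 in §5.1). By [7, Corollary 4.3], stable $L$-bundles exist only if each connected component $s$ of $J$ has type $\mathfrak{sl}(W_s)$ and the corresponding degree $d_s$ is prime to $p_s=\dim W_s$. The Dynkin diagram is a tree with at most one multiple edge. Hence, after replacing some $W_s$ by its dual, we have $V_i=\bigotimes_sV_{i,s}$, where each $V_{i,s}$ is an exterior or a symmetric power of $W_s$, possibly the zeroth one.

Choose operators $\mathsf g,\mathsf h$ of order $p_s$ in each $W_s$ with $\mathsf{gh}=\mathbf e(-d_s/p_s)\mathsf{hg}$. They act in all $V_i$. By Atiyah's classification, the stable $L$-bundles of a given degree are the bundles $\xi=\xi(u)$, $u\in\mathbb C^I$, described as follows. The sections of the vector bundle $\mathcal V_i(u)$ associated with $V_i$ are the $V_i$-valued functions with
$$f(x+1)=\mathsf gf(x),\qquad f(x+\eta)=\mathbf e(-\mu_ix-u_i)\,\mathsf hf(x).\tag{1}$$
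Here $\mu_i\in\mathbb Q$, and $\mathsf{gh}=\mathbf e(-\mu_i)\mathsf{hg}$ in $V_i$. The bundle $\mathfrak u_{l,\xi}$ is semistable of slope $\mu(l)=\sum l_i\mu_i$.

We assume throughout that $\mu_i\geqslant0$. The words "general $u$" mean: outside a countable union of proper analytic subsets. If all $\mu_i>0$, they mean: every $u$. For general $u$ we have $H^0(\mathfrak u^-_\xi)=H^1(\mathfrak u_\xi)=0$.

**1.2. The Belavin $R$-matrix.** Fix a component $s$. Put $W=W_s$, $p=p_s$ and $\hbar=(\delta_j,\delta_j)\tau$, where $j$ is a vertex of $s$. Let $T$ run over the $p^2$ operators $\mathsf g^a\mathsf h^b$. Define $\alpha,\beta$ by $\mathsf gT\mathsf g^{-1}=\mathbf e(\alpha)T$ and $\mathsf hT\mathsf h^{-1}=\mathbf e(\beta)T$. The Belavin $R$-matrix [8] (see also [6]) is
$$\mathbf R(z)=\frac1p\sum_T\mathbf e(\alpha z)\,\phi\Big(z,\frac\hbar p+\alpha\eta-\beta\Big)T\otimes T^{-1},\qquad B(z)=\frac{\mathbf R(z)}{\phi(z,\hbar)}.\tag{2}$$
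The function $\mathbf R$ has residue $\mathsf P$ at $z=0$. The shifts by $1$ and $\eta$ transform it by $\operatorname{Ad}(\mathsf g\otimes1)$ and $\mathbf e(-\hbar/p)\operatorname{Ad}(\mathsf h\otimes1)$.

The matrix $B$ is unitary, $B_{12}(z)B_{21}(-z)=1$, and satisfies the Yang–Baxter equation. We recall the reason. The function $\mathbf R_{12}(z)\mathbf R_{21}(-z)+\wp(z)$ has no poles. So it is a constant commuting with $\mathsf g,\mathsf h$ in each factor, and its trace shows that it equals $\wp(\hbar)$. The difference of the two sides of the Yang–Baxter equation then has no poles in the first variable. For generic $\hbar$ its multipliers force it to vanish.

It follows from (2) that $\theta(z+\hbar)B(z)$ is entire in $(z,\hbar)$, that $B(0)=\mathsf P$, and that
$$B(z)=1+\hbar\big(r_s(z)+(\tfrac1p-1)\rho(z)\big)+O(\hbar^2).$$
Here $r_s(z)\in\mathfrak{sl}(W)^{\otimes2}$ is the classical elliptic $r$-matrix, with residue $\mathsf P-\frac1p$.

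Let $x^{(a)}$ be the point $x=(x_1,\dots,x_n)$ with $x_a,x_{a+1}$ interchanged. The formula
$$(c_af)(x^{(a)})=\mathsf P_{a,a+1}B_{a,a+1}(x_a-x_{a+1})f(x)\tag{3}$$
defines an action of $S_n$ on meromorphic $W^{\otimes n}$-valued functions. Let $\bar c_a$ be defined in the same way by $\bar B(z)=(z+\hbar\mathsf P)/(z+\hbar)$. A bar will always denote the rational analogue.

**Proposition 1.** *There is a $GL(W^{\otimes n})$-valued function $\Phi(x,\tau)$, holomorphic near the origin, such that $\Phi(x,0)=1$ and $c_a\Phi=\Phi\bar c_a$.*

**Proof.** Put $z=x_{a+1}-x_a$ and $\sigma_a=c_a+\hbar z^{-1}(c_a-1)$. These are the degenerate Demazure–Lusztig elements of $\mathbb C(x,\hbar)\rtimes S_n$, so they define another action of $S_n$. They preserve holomorphic germs at the origin, because $(z+\hbar)\mathsf PB(z)$ is holomorphic and equals $\hbar$ at $z=0$. At $\tau=0$ they act by ordinary permutations.

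For $v\in W^{\otimes n}$ put $\Phi v=\frac1{n!}\sum_{w}\sigma_w(w^{-1}v)$. Then $\Phi(x,0)=1$ and $\sigma_a\Phi v=\Phi\mathsf P_{a,a+1}v$. Since $c_a=(z+\hbar)^{-1}(z\sigma_a+\hbar)$, the required identity holds on constant vectors. Both sides are semilinear, so it holds on all functions. ∎

**1.3. The $R$-matrix of a parabolic subgroup.** We use the fusion procedure of [9], [10]. Let $V_{i,s}$ be $\Lambda^kW$ or $S^kW$, and take the sign $+$ or $-$ respectively. A *string* with centre $x$ is a sequence $x_1,\dots,x_k$ with mean $x$ and $x_a-x_{a+1}=\pm\hbar$.

For generic $\tau$ let $F_\tau\subset W^{\otimes k}$ be the common kernel of the operators $\theta(z+\hbar)B_{a,a+1}(z)|_{z=\pm\hbar}$. These spaces extend to a subbundle over the $\tau$-line, invariant under $\mathsf g,\mathsf h$. The rational analogue of $F_\tau$ is $V_{i,s}$. By Proposition 1, $F_\tau=\Phi V_{i,s}$ for small $\tau$, so $F_0=V_{i,s}$. Vector bundles on $\mathbb C$ are trivial, and $\mathsf g,\mathsf h$ generate a finite group. So we can identify $F_\tau$ with $F_0$ holomorphically and equivariantly.

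Exchange two adjacent strings by a product of the operators (3). By the Yang–Baxter equation this respects the spaces $F_\tau$. Taking the tensor product over $s$, we get unitary solutions $B_{ij}(z)\in\operatorname{End}(V_i\otimes V_j)$ of the Yang–Baxter equation. Here $z$ is the difference of the centres. Their rational analogues $\bar B_{ij}$ commute with $\mathfrak l$.

Put $b_{jk}=(\delta_j,\delta_k)\tau$. Define $\bar R_{ij}=\bar\psi_{ij}\bar B_{ij}$, where the scalar $\bar\psi_{ij}$ is fixed by
$$\bar R_{ij}(z)\,e_i\otimes e_j=\frac{z+b_{ij}}{z-b_{ij}}\,e_i\otimes e_j.\tag{4}$$
By homogeneity $\bar\psi_{ij}=\prod_\nu(z+a_\nu\tau)/(z+a'_\nu\tau)$ for some constants $a_\nu,a'_\nu$. We set
$$R_{ij}(z)=\psi_{ij}(z)B_{ij}(z),\qquad\psi_{ij}(z)=\prod_\nu\frac{\theta(z+a_\nu\tau)}{\theta(z+a'_\nu\tau)}.$$

We need one more eigenvalue. For the fused rational $R$-matrix, the ratio of the eigenvalue on the component next to the Cartan component to the eigenvalue on the Cartan component is known [9]. It is $(z-\hbar)/(z+\hbar)$ for $\Lambda^kW\otimes\Lambda^kW$ and $(z-k\hbar)/(z+k\hbar)$ for $S^kW\otimes S^kW$. So let $j\in J$ be adjacent to $i\in I$, and put $e'=[e_j,e_i]$. On the span of $e_i\otimes e'$ and $e'\otimes e_i$ we have
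$$\bar R_{ii}(z)=\frac{z+b_{ii}}{z-b_{ii}}\cdot\frac{z-2b_{ij}\mathsf P}{z-2b_{ij}}.\tag{5}$$

Let $\Omega=\Omega_0+\Omega_{\mathfrak z}$ be the Casimir tensor of $\mathfrak l=[\mathfrak l,\mathfrak l]\oplus\mathfrak z$ for the invariant form of $\mathfrak g$. Let $r_0(z)$ be the linear combination of the $r_s(z)$ with residue $\Omega_0$. Let $\kappa_{ij}$ be the scalar by which $2\Omega_{\mathfrak z}$ acts in $V_i\otimes V_j$.

**Proposition 2.** *The $R_{ij}$ are unitary and satisfy the Yang–Baxter equation. They are holomorphic in $(z,\tau)$ outside the divisors $z\in a\tau+\Gamma$, where $a$ runs over a finite set. Moreover:*

1. *$R_{ij}(z)=1+2\tau\big(r_0(z)+\Omega_{\mathfrak z}\rho(z)\big)+O(\tau^2)$.*
2. *The shifts by $1$ and $\eta$ transform $R_{ij}$ by $\operatorname{Ad}(\mathsf g\otimes1)$ and $\mathbf e(-\kappa_{ij}\tau)\operatorname{Ad}(\mathsf h\otimes1)$.*
3. *Proposition 1 holds for the actions on $V^{\otimes d}$-valued functions defined by $R$ and $\bar R$.*

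**Proof.** By (4), $\bar\psi_{ij}(z)\bar\psi_{ji}(-z)=1$. Since $\theta$ is odd, the same holds for $\psi$. This gives the first assertions.

By construction, the term of first order is $2\tau(r_0+c\rho)$ with a scalar $c$. Its residue is the same as for $\bar R_{ij}$, so $\Omega_0+c$ acts on $e_i\otimes e_j$ by $(\delta_i,\delta_j)$. So does $\Omega$, and 1 follows. By construction, 2 holds with some constant in place of $\kappa_{ij}$, and 1 determines this constant.

For 3, restrict the functions $\Phi$ to strings and take their tensor product over $s$. Then multiply by $\prod_{a<b}(\psi_{i_ai_b}/\bar\psi_{i_ai_b})(x_a-x_b)^{-1/2}$. This factor is holomorphic at the origin and equals $1$ at $\tau=0$. ∎

**1.4. Definition of the algebra.** For $l\in\mathbb N^I$ let $\mathcal E^{(l)}=\prod_iS^{l_i}\mathcal E$ be the variety of coloured divisors. For sheaves on $\mathcal E^{(l)}$ and $\mathcal E^{(l')}$, let $\mathcal F\star\mathcal F'$ be the direct image of $\mathcal F\boxtimes\mathcal F'$ under addition of divisors. This map is finite. So $\star$ is exact, and $H^*(\mathcal F\star\mathcal F')=H^*(\mathcal F)\otimes H^*(\mathcal F')$.

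Let $\kappa_i=(\kappa_{ij})_j$ and $\kappa l=\sum l_i\kappa_i$. Put
$$\mathcal T_l(u)=\bigoplus\mathcal V_{i_1}(u)\star\mathcal V_{i_2}(u+\tau\kappa_{i_1})\star\dots\star\mathcal V_{i_d}(u+\tau\kappa_{i_1}+\dots+\tau\kappa_{i_{d-1}}).$$
The sum is over the words containing each colour $i$ exactly $l_i$ times. We regard $\tau$ as a variable, so this is a sheaf on $\mathcal E^{(l)}\times\mathbb C$.

By Proposition 2, formula (3) with $R$ in place of $B$ defines an action $w\mapsto c_w$ of $S_d$ on the meromorphic sections of $\mathcal T_l(u)$. Let $\operatorname{Sym}=\sum_wc_w$. Invariant sections $f$ of $\mathcal T_l(u)$ and $f'$ of $\mathcal T_{l'}(u+\tau\kappa l)$ have the associative shuffle product
$$f*f'=\frac1{d!\,d'!}\operatorname{Sym}(f\otimes f').\tag{6}$$

We define two sheaves.

- $\mathcal N_l(u)=\operatorname{Sym}\mathcal T_l(u)$.
- $\mathcal Q_l(u)$ consists of the meromorphic sections $f$ which have no pole along $\tau=0$ and satisfy $\tau^mf\in\mathcal N_l(u)$ for some $m$.

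Both are coherent subsheaves of a vector bundle $\mathcal T_l(u)(Y)$, where $Y$ is a sum of shifted diagonals containing the poles of all $c_w$. So both are flat over the $\tau$-line. They are closed under (6) and coincide for $\tau\ne0$. The fibre of $\mathcal Q_l$ at $\tau=0$ embeds in the sheaf of symmetric meromorphic functions.

Let $Q_l(u,\tau)$ be the space of global sections of the fibre of $\mathcal Q_l(u)$ at $\tau$. Let $Q_l$ be the space of families $f(u)\in Q_l(u,\tau)$ meromorphic in $u$. The algebra
$$Q_{\mu,P}(\mathcal E,\tau)=\bigoplus_lQ_l$$
has the product $(ff')(u)=f(u)*f'(u+\tau\kappa l)$ for $f\in Q_l$. Its component $Q_0$ is the field of meromorphic functions of $u$, and dimensions are taken over this field. For $J=\varnothing$, (6) is the product of [2], up to the sign of $\tau$ and a renormalization by theta factors.

## §2. Vanishing of cohomology.

In this paragraph $\tau$ is fixed. For $c\in\mathbb C$ let $\mathcal L_c$ be the line bundle on $\mathcal E$ with multipliers $1$ and $\mathbf e(-c)$. Let $\Sigma_i:\mathcal E^{(l)}\to\mathcal E$ be the sum of the points of colour $i$, and put $\mathcal L_u=\bigotimes_i\Sigma_i^*\mathcal L_{u_i}$.

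Consider coherent sheaves $\mathcal A_l(u)=\mathcal A_l(0)\otimes\mathcal L_u$ on $\mathcal E^{(l)}$, with $\mathcal A_0=\mathbb C$. Suppose that for some matrix $\kappa$ they have associative unital products
$$\mathcal A_l(u)\star\mathcal A_{l'}(u+\tau\kappa l)\to\mathcal A_{l+l'}(u),$$
compatible with twisting by $\mathcal L_u$. Let $A_D$ be the completed stalk at a divisor $D$. We trivialize the bundles $\mathcal L_u$ by lifting points to $\mathbb C$, so $A_D$ does not depend on $u$. We call $\mathcal A$ a *factorizable algebra of slope $\mu$* if two conditions hold.

1. Translation of all points by $t\in\mathbb C$ identifies $\mathcal A_l(u)$ with $\mathcal A_l(u+t\mu)$, compatibly with the products.
2. There is a finite set $S=-S\subset\mathcal E$ containing $0$ with the following property. Call $D',D''$ *separated* if no point of $D'$ differs from a point of $D''$ by an element of $S$. Then for separated divisors the product $A_{D'}\hat\otimes A_{D''}\to A_{D'+D''}$ is an isomorphism.

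**Proposition 3.** *The fibres of $\mathcal N$ and $\mathcal Q$ at any $\tau$ are factorizable algebras of slope $\mu$.*

**Proof.** Condition 1 follows from (1), since $R$ depends on differences only.

Let $S$ consist of $0$ and the points $\pm a\tau$ from Proposition 2. Work in the family, near $(D'+D'',\tau)$ with $D',D''$ separated. The operators which exchange a point of $D'$ with a point of $D''$ are holomorphic and invertible. Hence the stalk of $\mathcal T$ is the direct sum, over all shuffles $w$, of the images under $c_w$ of the product of its stalks at $D'$ and $D''$.

It follows that (6) maps the external product of the stalks of $\mathcal N$ onto the stalk of $\mathcal N$. This map is injective, because an external product of embeddings of sheaves flat over the $\tau$-line is an embedding. The external product of the stalks of $\mathcal Q$ remains embedded modulo $\tau$, so it is the stalk of $\mathcal Q$. Now restrict these isomorphisms to the fibre. ∎

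Let $\mathcal A$ be factorizable and $l\ne0$. Let $\mathcal B_l(u)$ be the component of weight $l$ of the reduced bar complex. Its term of degree $-k$ is
$$\bigoplus_{l^1+\dots+l^k=l,\ l^a\ne0}\mathcal A_{l^1}(u)\star\mathcal A_{l^2}(u+\tau\kappa l^1)\star\dots\star\mathcal A_{l^k}(u+\tau\kappa(l-l^k)).$$

**Proposition 4.** *The cohomology sheaf $\mathcal H^{-k}(\mathcal B_l(u))$ has support of dimension at most $k$.*

**Proof.** Join two points of a divisor $D$ if their difference lies in $S$. Call the connected components *clusters*. The divisors with at most $k$ clusters form a set of dimension at most $k$.

Put $A=\bigoplus_DA_D$. The completed stalk of $\mathcal H^{-k}$ at $D$ is $\operatorname{Tor}^A_k(\mathbb C,\mathbb C)_D$. Here Tor is computed by bar complexes with completed tensor products. These products are exact on finitely generated modules, so the usual rules apply. It suffices to prove that for a separated decomposition $D=D'+D''$
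$$\operatorname{Tor}^A(\mathbb C,\mathbb C)_D\cong\operatorname{Tor}^A(\mathbb C,\mathbb C)_{D'}\hat\otimes\operatorname{Tor}^A(\mathbb C,\mathbb C)_{D''}.\tag{7}$$
Indeed, each cluster then contributes at least $1$ to the homological degree.

Let $A',A''$ be the subalgebras formed by the divisors with support in that of $D'$, respectively $D''$. Replace $A$ by the subalgebra attached to the union of the supports. By condition 2, $A=A''\hat\otimes A'$ as a right $A'$-module, and $A\otimes_{A'}\mathbb C$ is the quotient algebra $A''$. So
$$\operatorname{Tor}^A(\mathbb C,A'')=\operatorname{Tor}^{A'}(\mathbb C,\mathbb C).$$

Resolve $\mathbb C$ by $A''\hat\otimes\operatorname{Bar}(A'')$, and filter this resolution by the weight of the second factor. On the graded pieces the differential acts in the second factor only. After applying $\mathbb C\otimes^{\mathbf L}_A-$, the associated graded complex becomes $\operatorname{Bar}(A')\hat\otimes\operatorname{Bar}(A'')$. Only one graded piece contributes in degree $D$, and we get (7). ∎

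**Theorem 1.** *Let $\mathcal A$ be a factorizable algebra of rational slope $\mu$, with all $\mu_i\geqslant0$. Then $H^j(\mathcal A_l(u))=0$ for all $j>0$, all $l$ and general $u$.*

**Proof.** First let $l\ne0$ and $\mu(l)=0$. Then $\mathcal A_l(u)$ is invariant under translations. So are its higher direct images under $\sum_i\Sigma_i$, which are therefore iterated extensions of line bundles of degree zero. Adding $c$ to all $u_i$ twists them by $\mathcal L_c$. Hence $\mathcal A_l(u)$ has no cohomology at all for general $u$.

Now let $\mu(l)>0$ and $\mathcal H=\mathcal H^{-k}(\mathcal B_l(u))$. Choose $N>0$ with all $N\mu_i\in\mathbb Z$, and put $\Sigma=\sum_iN\mu_i\Sigma_i$. Translation by $t$ moves $\Sigma$ by $N\mu(l)t$ and twists $\mathcal H$ by $\Sigma^*\mathcal L_{t/N}$. So each sheaf $\mathcal G=R^j\Sigma_*\mathcal H$ satisfies
$$t^*\mathcal G\cong\mathcal G\otimes\mathcal L_{ct}\quad\text{for all }t,\qquad c=\frac1{N^2\mu(l)}>0.$$
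Thus $\mathcal G$ is locally free, and its Harder–Narasimhan factors satisfy the same relation. Their determinants show that they have slope $c$. So $H^1(\mathcal G)=0$.

Translations preserve the support of $\mathcal H$ and permute the fibres of $\Sigma$ transitively. By Proposition 4 the support meets each fibre in dimension at most $k-1$. Hence $R^j\Sigma_*\mathcal H=0$ for $j\geqslant k$, and so $H^j(\mathcal H)=0$ for $j\geqslant k$. For the hypercohomology this gives
$$\mathbb H^j(\mathcal B_l(u))=0\quad\text{for }j\geqslant0.\tag{8}$$

We finish by induction on $l$. The sheaf $\mathcal A_l(u)$, placed in degree $-1$, is a subcomplex of $\mathcal B_l(u)$. The quotient $\mathcal C$ lies in degrees $\leqslant-2$. By induction and the Künneth formula its terms have no higher cohomology, so $\mathbb H^j(\mathcal C)=0$ for $j\geqslant-1$. In the exact sequence
$$\mathbb H^{j-2}(\mathcal C)\to H^j(\mathcal A_l(u))\to\mathbb H^{j-1}(\mathcal B_l(u))$$
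both outer terms vanish for $j\geqslant1$. ∎

## §3. The limit to the enveloping algebra.

We begin with the rational $R$-matrix. Identify the tensor algebra $T(V[x])[\tau]$ with $\bigoplus_dV^{\otimes d}[x_1,\dots,x_d,\tau]$. Let $K$ be the kernel of $\overline{\operatorname{Sym}}=\sum_w\bar c_w$. It is a two-sided ideal. Let $K_0\subset T(V[x])$ be its image at $\tau=0$.

We use the following presentation. The Lie algebra $\mathfrak n[x]$, where $\mathfrak n$ is the positive nilpotent part of $\mathfrak g$, is defined by the generators $e_kx^r$ and the relations
$$[e_jx^{r+1},e_kx^{r'}]=[e_jx^r,e_kx^{r'+1}],\tag{9}$$
$$\operatorname{ad}(e_jx^{r_1})\cdots\operatorname{ad}(e_jx^{r_m})\,e_kx^{r'}=0,\qquad j\ne k,\ m=1-a_{jk}.\tag{10}$$
This is proved in [12, §§1.2–1.3] for Laurent polynomials in $t$. The polynomial version follows by putting $t=1+x$. Indeed, each weight component is a graded module over the symmetric polynomials, and inverting $\prod(1+x_a)$ kills no homogeneous element.

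**Proposition 5.** *$K_0$ contains the kernel of the surjection $T(V[x])\to U(\mathfrak u[x])$.*

**Proof.** *Step 1: $K_0$ is stable under $\mathfrak l[x]$.* The algebra $\mathfrak z[x]$ acts by multiplication by symmetric polynomials, and these commute with all $\bar c_w$. For a component $s$, introduce an auxiliary copy of $W_s$ with number $0$, and put
$$M(y)=\Big(1+\frac{\hbar\mathsf P_{0n}}{y-x_n}\Big)\cdots\Big(1+\frac{\hbar\mathsf P_{01}}{y-x_1}\Big).$$
Here $x_1,\dots,x_n$ are the points of all the strings for $s$. By the Yang–Baxter equation $M(y)$ preserves the fused spaces and commutes with all $\bar c_w$. So the matrix elements of the coefficient of $y^{-r-1}$ in $(M(y)-1)/\hbar$ preserve $K$. At $\tau=0$ they give the action of $\mathfrak{gl}(W_s)x^r$.

Thus we can form the Lie algebra $\mathfrak a=(T(V[x])/K_0)\rtimes\mathfrak l[x]$. It contains the elements $e_kx^r$ for all vertices $k$. We check (9) and (10) in $\mathfrak a$.

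*Step 2: relation (9).* If $j$ or $k$ lies in $J$, it holds already in $\mathfrak l[x]$ or $V[x]$. If $j,k\in I$, then by (4) the operator $\bar c_1$ sends $(x-y-b_{jk})f(x,y)\,e_j\otimes e_k$ to $(x-y+b_{jk})f(x,y)\,e_k\otimes e_j$. Here $x,y$ are the variables attached to $e_j,e_k$. The difference lies in $K$, and at $\tau=0$ it gives (9).

*Step 3: relation (10).* For $j\in J$ it holds already in $\mathfrak l[x]$ or $V[x]$. So let $j=i\in I$. By (9) the elements $e_ix^r$ commute with each other. Therefore the action of the Cartan currents reduces (10) to the single relation $\operatorname{ad}(e_i)^me_k=0$.

Consider the scalar shuffle algebra with kernel $\zeta_{jk}(z)=1+b_{jk}/z$. Let $1_k$ be the constant function of one variable of colour $k$. Put $F_n=\prod_{a\leqslant n}(x_a-y)^{-1}$, where the $x_a$ have colour $i$ and $y$ has colour $k$. Then
$$[1_i,F_n]=(n+1)(2b_{ik}+nb_{ii})F_{n+1}.$$
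Indeed, the left side divided by $F_{n+1}$ is a homogeneous polynomial of degree one which is odd in $\tau$. So it equals its term of first order in $\tau$. Taking $n=-a_{ik}$, we get
$$\operatorname{ad}(1_i)^m1_k=0.\tag{11}$$

Let $k\in I$. By (4), on tensor products of the vectors $e_i,e_k$ the multiplication by $\prod_{a<b}\zeta_{i_ai_b}(x_a-x_b)$ turns $\bar c_w$ into ordinary permutations. So (11) says that $\operatorname{ad}(e_i)^me_k\in K$.

Let $k\in J$. We may assume $a_{ik}<0$. Put $e'=[e_k,e_i]$. Let $v_a\in V_i^{\otimes m}$ have $e'$ in place $a$ and $e_i$ elsewhere. Define a $\mathbb C(x_1,\dots,x_m,\tau)$-linear map by
$$\Psi(v_a)=\frac1{x_a-y}\prod_{b<a}\zeta_{ik}(x_b-y)\prod_{b>a}\zeta_{ik}(y-x_b)\prod_{b<b'}\zeta_{ii}(x_b-x_{b'}).$$
It is injective, as one sees at $\tau=0$. For two variables, $\Psi(v_1+v_2)$ and $\Psi(v_1-v_2)$ equal
$$\zeta_{ii}(x_1-x_2)\frac{x_1+x_2-2y}{(x_1-y)(x_2-y)},\qquad\zeta_{ii}(x_1-x_2)\frac{x_2-x_1-2b_{ik}}{(x_1-y)(x_2-y)}.$$
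Comparing with (4) and (5), we see that $\Psi$ turns each $\bar c_a$ into the transposition of $x_a,x_{a+1}$. Hence $\Psi\,\overline{\operatorname{Sym}}(\operatorname{ad}(e_i)^{m-1}e')$ is proportional to the left side of (11). So $\operatorname{ad}(e_i)^{m-1}e'\in K$.

We have obtained a homomorphism $\mathfrak n[x]\to\mathfrak a$ which is the identity on $V[x]$. Its restriction to $\mathfrak u[x]$ proves the proposition. ∎

At $\tau=0$ the sheaves on all the $\mathcal E^{(l)}$ form a symmetric tensor category with product $\star$. Place $\mathfrak u_{l,\xi}$ on the small diagonal of $\mathcal E^{(l)}$. This gives a Lie algebra in the category. Let $\mathcal U=\bigoplus\mathcal U_l$ be its enveloping algebra. It is a quotient of $\mathcal T|_{\tau=0}$, and by the Poincaré–Birkhoff–Witt theorem it is isomorphic as a sheaf to the symmetric algebra. By the Künneth formula, for general $u$ we have
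$$H^0(\mathcal U)=U(H^0(\mathfrak u_\xi)),\qquad\sum_l\chi(\mathcal U_l)w^l=\prod_{l\ne0}(1-w^l)^{-\mu(l)\dim\mathfrak u_l}.\tag{12}$$

**Proposition 6.** *The surjection $\mathcal T|_{\tau=0}\to\mathcal N|_{\tau=0}$ factors through $\mathcal U$.*

**Proof.** We check this on completed stalks. At $\tau=0$, any two divisors with disjoint supports are separated, and the exchange operators between them are ordinary flips. So the stalks of both $\mathcal N|_{\tau=0}$ and $\mathcal U$ are tensor products over the points of the support, and both maps reorder the tensor factors in the same way.

It remains to consider a divisor supported at one point, which we translate to $0$. By part 3 of Proposition 2, the completed kernel of $\operatorname{Sym}$ is $\Phi\hat K$. Since $\Phi=1$ at $\tau=0$, its image at $\tau=0$ is $\hat K_0$. Now apply Proposition 5. ∎

## §4. The commutative limit and the Hamiltonian structure.

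**4.1. Functions on the moduli space.** Let $u$ be general. The central series of $\mathfrak u^-$ presents $\mathcal M_\xi$ as a tower of affine bundles. It is a fine moduli space, and $\mathbb C[\mathcal M_\xi]$ is a graded polynomial ring with space of generators $H^0(\mathfrak u_\xi)$ [13, §4 and Appendix]. So its Hilbert function is the product in (12).

The cotangent space to the moduli space of $P$-bundles at $\mathcal P$ is $H^0((\mathfrak g/\mathfrak u^-)_{\mathcal P})$. Up to a constant factor, the Hamiltonian structure of [1] (see also [21]) is the composition
$$H^0((\mathfrak g/\mathfrak u^-)_{\mathcal P})\to H^1(\mathfrak u^-_{\mathcal P})\to H^1(\mathfrak p_{\mathcal P}).\tag{13}$$
It is tangent to the fibres $\mathcal M_\xi/Z$ of the map $\mathcal P\mapsto\xi$.

Fix $z_0\in\mathcal E$, and put $\mathcal E^\circ=\mathcal E\setminus z_0$ and $t=z-z_0$. Let $\mathcal M^\circ$ classify the points of $\mathcal M_\xi$ together with a splitting, that is, a reduction to $\xi$, on the formal disc at $z_0$. It is the projective limit of the spaces $\mathcal M_{\xi_m}$, where $\xi_m$ is obtained by twisting all $\mathcal V_i$ by $\mathcal O(mz_0)$. We have $\mathbb C[\mathcal M_\xi]\subset\mathbb C[\mathcal M^\circ]$.

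The Lie algebra $\mathfrak u^-((t))$ acts transitively on $\mathcal M^\circ$ by regluing. The residue pairing identifies the cotangent space at $\mathcal P$ with the space of algebraic sections $\Gamma(\mathcal E^\circ,(\mathfrak g/\mathfrak p)_{\mathcal P})$.

Let $V^-\subset\mathfrak u^-$ be the space dual to $V$. Take distinct points $x_1,\dots,x_d\in\mathcal E^\circ$, vectors $v_a\in V^-$, and parameters $\epsilon_a$ with $\epsilon_a^2=0$. Let $\mathcal P_\epsilon$ be obtained from the split bundle by regluing at each $x_a$ with $\exp(\epsilon_av_a/(z-x_a))$. For a homogeneous function $\varphi$ of total degree $d$, define a $V^{\otimes d}$-valued function $\hat\varphi$ by
$$\varphi(\mathcal P_\epsilon)=\epsilon_1\cdots\epsilon_d\,\big(\hat\varphi(x_1,\dots,x_d),\,v_1\otimes\dots\otimes v_d\big).$$
The map $\varphi\mapsto\hat\varphi$ sends products to the products (6) at $\tau=0$.

We fix the sign of the residue pairing as follows: if $\alpha=d\varphi$, then $(v,\alpha(x))$ is the derivative of $\varphi$ along one more regluing at $x$ with vector $v$. In degree one, $\varphi\mapsto\hat\varphi$ is then the identity map of $\Gamma(\mathcal E^\circ,\bigoplus\mathcal V_i)$.

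**4.2. The bracket.** The bundle $[\mathfrak l,\mathfrak l]_\xi$ has no cohomology. Hence
$$\mathfrak l((t))=\Gamma(\mathcal E^\circ,\mathfrak l_\xi)\oplus\mathfrak l_+,\qquad\mathfrak l_+=[\mathfrak l,\mathfrak l][[t]]\oplus\mathfrak zt^{-1}\oplus t\mathfrak z[[t]].$$
Let $\varphi,\psi\in\mathbb C[\mathcal M^\circ]$. Lift their differentials at $\mathcal P$ to sections $\alpha,\beta$ of $\mathfrak g_{\mathcal P}$ over $\mathcal E^\circ$. Use the splitting at $z_0$ to write $\alpha=\alpha^-+\alpha^0+\alpha^+$, according to $\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u$. Choose the lift so that $\alpha^0\in\mathfrak l_+$, and put
$$\{\varphi,\psi\}(\mathcal P)=\operatorname{Res}_{z_0}(\alpha^-,\beta^+).$$
The lift $\alpha$ is unique up to a section of $\mathfrak u^-_{\mathcal P}$. By the residue theorem this does not change the result. The construction works over any base ring, so it defines a graded biderivation of $\mathbb C[\mathcal M^\circ]$.

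Put
$$r(x,y)=r_0(x-y)+\Omega_{\mathfrak z}\big(\rho(x-y)-\rho(x-z_0)+\rho(y-z_0)\big).$$

**Proposition 7.**

1. *The map $\varphi\mapsto\hat\varphi$ is injective.*
2. *$\mathbb C[\mathcal M^\circ]$ is generated by its elements of degree one under the product and the bracket.*
3. *On $Z$-invariant rational functions on $\mathcal M_\xi$ the bracket is (13), up to sign.*
4. *We have*
$$\widehat{\{\varphi,\psi\}}=\sum_{X}\ \sum_{b\in X,\ a\notin X}r_{ab}(x_a,x_b)\,\hat\varphi(x_X)\otimes\hat\psi(x_{X^c}),\tag{14}$$
*where $X$ runs over the subsets of $\deg\varphi$ arguments.*

**Proof.** 1. Suppose that $\deg\varphi>0$ and $\hat\varphi=0$. Then the $V$-component of $d\varphi$ vanishes at all the points $\mathcal P_\epsilon$. So $\widehat{y\varphi}=0$ for every $y\in V^-((t))$. By induction on the degree, $y\varphi=0$. These elements $y$ generate $\mathfrak u^-((t))$, so $\varphi$ is constant, and hence zero.

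2. The bracket vanishes at the split bundle. Reglue this bundle at $z_0$ by $\exp(\epsilon y)$, where $y\in\mathfrak u^-((t))$ and $\epsilon^2=0$. Let $\alpha_0,\beta_0\in\Gamma(\mathcal E^\circ,\mathfrak u_\xi)$ be the differentials at the split bundle. Up to sign we can take $\alpha^-=\epsilon[y,\alpha_0]^-$, so the bracket equals $\pm\epsilon\operatorname{Res}(y,[\alpha_0,\beta_0])$. Thus on the space of generators $\Gamma(\mathcal E^\circ,\mathfrak u_\xi)$ it induces the Lie bracket. Since $\mathcal E^\circ$ is affine, this Lie algebra is generated in degree one. The claim follows by induction on the degree.

3. The differential of an invariant function lifts to a global section of $(\mathfrak g/\mathfrak u^-)_{\mathcal P}$. After adding an element of $\mathfrak z$, we have $\alpha^0\in\mathfrak l_+$. Then $\alpha^0+\alpha^+$ is a regular lift to $\mathfrak g_{\mathcal P}$ on the formal disc. So $\alpha^-$ is a Čech cocycle for the boundary map in (13).

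4. The bundle $\mathcal P_\epsilon$ is split outside the points $x_a$. So $\alpha$ is a rational section of $\mathfrak g_\xi$. At $x_a$ it has a simple pole with residue $\epsilon_a[v_a,\alpha(x_a)]$, and similarly for $\beta$. Apply the residue theorem to $(\alpha^-,\beta^+)$. The terms $([v_a,\alpha^-],\beta^+)$ and $(\alpha^-,[v_a,\beta^+])$ cancel, and there remains
$$\{\varphi,\psi\}(\mathcal P_\epsilon)=\sum_a\epsilon_a\big([\alpha^0(x_a),v_a],\beta(x_a)\big).$$

As a function of $z$, the kernel $r(z,y)$ has residue $\Omega$ at $y$ and no other poles in $\mathcal E^\circ$. Its expansion at $z_0$ lies in $\mathfrak l_+\otimes\mathfrak l$. Therefore
$$\alpha^0(z)=\sum_b\epsilon_b\big(r(z,x_b),[v_b,\alpha(x_b)]\big),$$
with the pairing taken in the second factor. Substituting and using the invariance of the form, we get
$$\{\varphi,\psi\}(\mathcal P_\epsilon)=\sum_{a\ne b}\epsilon_a\epsilon_b\big(v_a\otimes v_b,\ r(x_a,x_b)\,\beta(x_a)\otimes\alpha(x_b)\big).$$
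Finally, $\epsilon_b(v,\alpha(x_b))$ is the part of $\varphi(\mathcal P_\epsilon)$ containing $\epsilon_b$, with $v_b$ replaced by $v$. So the coefficient of $\epsilon_1\cdots\epsilon_d$ is (14). ∎

**Proposition 8.** *If $\varphi\in\mathbb C[\mathcal M_\xi]$ has weight $l$, then $\hat\varphi\in Q_l(u,0)$.*

**Proof.** Over $\mathcal E^\circ$ trivialize $\mathcal L_c$ by the function $\exp(c\rho(x-z_0))$. This removes the shifts of $u$. It replaces $R_{ij}(x-y)$ by
$$R_{ij}(x-y)\exp\big(\kappa_{ij}\tau(\rho(y-z_0)-\rho(x-z_0))\big)=1+2\tau\,r(x,y)+O(\tau^2).$$
So the sections of $\mathcal Q$ over the Stein spaces $(\mathcal E^\circ)^{(l)}\times\mathbb C$ form an algebra. It maps onto the algebra of sections of $\mathcal Q|_{\tau=0}$.

Compute $f'*f$ by first moving the arguments of $f'$ past those of $f$. We find that $(f'*f-f*f')/2\tau$ has no pole along $\tau=0$, so it is a section of $\mathcal Q$. Its value at $\tau=0$ is the right side of (14) for $f,f'$.

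Thus the sections of $\mathcal Q|_{\tau=0}$ over the sets $(\mathcal E^\circ)^{(l)}$ are closed under the product and under (14). By parts 2 and 4 of Proposition 7 they contain $\hat\varphi$ for all $\varphi\in\mathbb C[\mathcal M^\circ]$. For $\varphi\in\mathbb C[\mathcal M_\xi]$ the function $\hat\varphi$ does not depend on $z_0$. As $z_0$ varies, the sets $(\mathcal E^\circ)^{(l)}$ cover $\mathcal E^{(l)}$. ∎

## §5. Main results and examples.

**5.1. Quantization of the moduli space.**

**Theorem 2.** *Let $\xi(u)$ be stable $L$-bundles with all $\mu_i\geqslant0$.*

1. *For every $\tau\in\mathbb C$ the Hilbert function of $Q_{\mu,P}(\mathcal E,\tau)$ is*
$$\sum_l\dim Q_l\,w^l=\prod_{l\ne0}(1-w^l)^{-\mu(l)\dim\mathfrak u_l}.$$
*For every $\tau$ and general $u$, the spaces $Q_l(u,\tau)$ form a holomorphic vector bundle near $(u,\tau)$.*
2. *For general $u$, the map $\varphi\mapsto\hat\varphi$ is an isomorphism $\mathbb C[\mathcal M_{\xi(u)}]\cong\bigoplus_lQ_l(u,0)$. On fractions of weight zero, the Poisson bracket defined by the commutator is the Hamiltonian structure (13), up to a constant factor.*
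3. *With $\mathcal N$ in place of $\mathcal Q$, the same algebras for $\tau\ne0$ have the flat limit $U(H^0(\mathfrak u_\xi))$ at $\tau=0$.*

**Proof.** Fix $l$, and denote fibres at $\tau=0$ by the upper index $0$. Replacing $\xi$ by $\xi_m$ twists all our sheaves on $\mathcal E^{(l)}$ by the $m$-th power of an ample line bundle.

The families $\mathcal N_l$ and $\mathcal Q_l$ are flat and agree for $\tau\ne0$. So for $m\gg0$, by Propositions 7 and 8,
$$\chi(\mathcal N^0_l(m))=\chi(\mathcal Q^0_l(m))=\dim H^0(\mathcal Q^0_l(m))\geqslant\dim\mathbb C[\mathcal M_{\xi_m}]_l=\chi(\mathcal U_l(m)).$$
By Proposition 6, $\mathcal N^0_l$ is a quotient of $\mathcal U_l$. The Hilbert polynomial of the kernel is nonpositive for large $m$, so the kernel is zero. Thus $\mathcal N^0_l=\mathcal U_l$.

By flatness, all fibres of $\mathcal N_l$ and $\mathcal Q_l$ have the Euler characteristic (12). By Proposition 3 and Theorem 1 they have no higher cohomology for general $u$. Together with Grauert's base change theorem this proves 1 and 3. The injection $\mathbb C[\mathcal M_\xi]_l\to Q_l(u,0)$ is now bijective by dimensions.

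It remains to account for the shifts of $u$ in the commutator. Let $E_i$ be the derivation which multiplies weight $l$ by $l_i$. Put $\nabla_i=\partial/\partial u_i-\sum_a\rho(x_a-z_0)$, with the sum over the arguments of colour $i$. The computation in Proposition 8 gives
$$\frac{f'f-ff'}{2\tau}\Big|_{\tau=0}=\{f,f'\}+\frac12\sum_{i,j}\kappa_{ij}\big(\nabla_jf*E_if'-E_if*\nabla_jf'\big).$$
The last sum is a biderivation which vanishes on fractions of weight zero. Now apply part 3 of Proposition 7. ∎

**Remarks. 1.** Let $P_0$ be any parabolic subgroup, with Levi factor $L_0$ of any type. Take a component of Harder–Narasimhan type. By [7, Theorem 3.2], a general semistable $L_0$-bundle is induced from a stable bundle $\xi(u)$ for a fixed Levi subgroup $L\subset L_0$. Let $P\subset P_0$ be the corresponding parabolic subgroup. Then $\mu_i=0$ for the vertices of $L_0$ lying in $I$, and $\mu_i>0$ for the others. For general $u$ the part of $\mathfrak u_\xi$ of slope zero has no cohomology, so $P$ and $P_0$ give the same space $\mathcal M_\xi$ and the same bracket. Thus Theorem 2 covers all such components. As in [2], the coefficients are functions of $u$, which parametrizes a covering of the moduli space of $L_0$-bundles.

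**2.** We do not treat negative $\mu_i$, which occur in [2, §4.3].

**5.2. Case of a maximal parabolic subgroup.** Let $I$ consist of one vertex, and let $\mu>0$. Then a shift of $u$ can be replaced by a translation of the variables. Put
$$A(\tau)=\bigoplus_{d\geqslant0}Q_d(0,\tau),\qquad f\cdot f'=f*f'(x+d\kappa\tau/\mu)\quad\text{for }f\in Q_d(0,\tau).$$
Here all arguments of $f'$ are translated. This is a connected graded associative algebra over $\mathbb C$. Put $m_j=j\mu\dim\mathfrak u_j$.

**Theorem 3.** *For every $\tau$ the algebra $A(\tau)$ has Hilbert function $\prod_j(1-w^j)^{-m_j}$, and $A(0)$ is a polynomial ring. For all $\tau$ outside a countable set, $A(\tau)$ is a left and right noetherian domain and is Artin–Schelter regular of dimension $\sum_jm_j$.*

**Proof.** The first assertion is part of Theorem 2. The second follows by a standard specialization argument.

Trivialize the vector bundles $Q_d(0,\tau)$ over $\mathbb C$ so that the bases at $\tau=0$ consist of monomials. The structure constants generate a countable ring $\Lambda$ of entire functions. For $\tau$ outside a countable set, evaluation at $\tau$ embeds $\Lambda$ in $\mathbb C$. By Chevalley's extension theorem there is a valuation ring $O$ of $\mathbb C$ which contains $\Lambda$ and whose maximal ideal meets $\Lambda$ in the functions vanishing at $0$.

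We obtain an $O$-form $A_O$ of $A(\tau)$, free of finite rank in each degree, whose reduction is a polynomial ring. Any subspace of $Q_d(0,\tau)$ meets $A_O$ in a direct summand. So it has a reduction of the same dimension.

A nonzero homogeneous element can be scaled to have nonzero reduction, so $A(\tau)$ is a domain. A strictly increasing chain of graded one-sided ideals reduces to a strictly increasing chain of ideals of the polynomial ring. So $A(\tau)$ is noetherian.

By Nakayama's lemma in each degree, the Koszul resolution of the residue field lifts step by step to a graded free resolution of $O$ over $A_O$, with the same ranks. The dual complex is, in each degree, a complex of finite free $O$-modules. Its reduction has one-dimensional cohomology, located at the last term. Hence its own cohomology is a single copy of $O$ at the last term. Tensoring with $\mathbb C$ gives the regularity. ∎

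**5.3. Examples.** Let $i$ be the trivalent vertex in type $D$ or $E$. Then $V=W_1\otimes W_2\otimes W_3$, and
$$R(z)=\frac{\theta(z+2\tau)}{\theta(z-2\tau)}\,B_{W_1}(z)\otimes B_{W_2}(z)\otimes B_{W_3}(z),\qquad\hbar=2\tau.$$
The table lists one family for each exceptional Lie algebra. In it $k$ is a positive integer.

| $\mathfrak g$ | $V$ | $\mu$ | $k$ prime to | $(m_1,m_2,\dots)$ |
|---|---|---|---|---|
| $G_2$ | $S^3\mathbb C^2$ | $k/2$ | $2$ | $(2k,k)$ |
| $F_4$ | $\mathbb C^2\otimes S^2\mathbb C^3$ | $k/6$ | $6$ | $(2k,2k,k)$ |
| $E_6$ | $\mathbb C^2\otimes\mathbb C^3\otimes\mathbb C^3$ | $k/6$ | $2$ | $(3k,3k,k)$ |
| $E_7$ | $\mathbb C^2\otimes\mathbb C^3\otimes\mathbb C^4$ | $k/12$ | $6$ | $(2k,3k,2k,k)$ |
| $E_8$ | $\mathbb C^2\otimes\mathbb C^3\otimes\mathbb C^5$ | $k/30$ | $30$ | $(k,2k,2k,2k,k,k)$ |

**Remarks. 1.** For large $\mu$ the Lie algebra $H^0(\mathfrak u_\xi)$ is generated in degree one. By part 3 of Theorem 2, so is $A(\tau)$ for $\tau$ outside a countable set. It is then simply the algebra generated by the vector theta functions (1) under the shuffle product.

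**2.** We do not know whether the countable set in Theorem 3 is really needed.

## §6. Case of a Kac–Moody root system.

Let $\Delta$ be the root system of a finite graph without loops or multiple edges. So $(\delta_i,\delta_i)=2$, and $(\delta_i,\delta_j)=-1$ for adjacent vertices. Let $n_i\geqslant0$ be integers, and let $\tau$ have infinite order in $\mathcal E$.

We recall the definition from [2] in terms of sheaves. Let $\mathcal W_l(u)$ be the sheaf of functions of the variables $x_{\alpha,i}$, $1\leqslant\alpha\leqslant l_i$, with the following properties.

1. They are symmetric in each colour, and have multipliers $1$ and $\mathbf e(-n_ix_{\alpha,i}-u_i+(\delta_i,l)\tau)$ in $x_{\alpha,i}$.
2. They have at most simple poles on the divisors $x_{\alpha,i}=x_{\beta,j}$ for adjacent $i,j$, and no other poles.
3. They vanish when $x_{1,i}-\tau=x_{1,j}=x_{2,i}+\tau$ for adjacent $i,j$.

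These sheaves are closed under the shuffle product with kernel $\theta(x-x'-(\delta_i,\delta_j)\tau)/\theta(x-x')$, with $\kappa_{ij}=-2(\delta_i,\delta_j)$. The component of weight $l$ of $Q_{n,\Delta}(\mathcal E,\tau)$ has dimension $\dim H^0(\mathcal W_l(u))$ for general $u$. (The invariance under translations imposed in [2] only changes the field of coefficients.)

Let $A_\gamma(q)$ be the Kac polynomial. It counts the absolutely indecomposable representations of dimension $\gamma$ over $\mathbb F_q$, for any orientation of the graph.

**Theorem 4.** *The Hilbert function of $Q_{n,\Delta}(\mathcal E,\tau)$ is $\prod_{\gamma\in\Delta^+}(1-w^\gamma)^{-n(\gamma)A_\gamma(1)}$.*

**Proof.** *Step 1: vanishing.* Take $S=\{0,\pm\tau,\pm2\tau\}$. For separated divisors the kernel of the product is invertible, and each pole and each condition 3 involves only one of the two divisors. So $\mathcal W$ is factorizable of slope $n$. By Theorem 1 it suffices to compute $\chi(\mathcal W_l)$.

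*Step 2: a filtration.* We use the specialization to strings, as in [19], [20]. Let $\lambda=(\lambda_i)$ be a tuple of partitions of the numbers $l_i$. For $a=(i,k)$ let $m_a$ be the number of parts of $\lambda_i$ equal to $k$. For each such part, set $k$ variables of colour $i$ equal to $y,y+2\tau,\dots,y+2(k-1)\tau$. Let $\phi_\lambda(f)$ be the result of this substitution in the numerator $f\prod\theta(x_{\alpha,i}-x_{\beta,j})$, where the product is over all edges.

Choose a total order refining the dominance order. Let $\mathcal F_\lambda$ be the intersection of the kernels of $\phi_{\lambda'}$ for $\lambda'>\lambda$. Take $f\in\mathcal F_\lambda$ and two strings of lengths $k\geqslant k'$.

- Suppose the colours are equal. Then $\phi_\lambda(f)$ vanishes when a point of the second string continues the first string at either end, since the points then form strings of a greater type. This gives $2k'$ distinct theta factors.
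- Suppose the colours are adjacent. Substitute the first string only. By condition 3 the result vanishes when any variable of the second string equals one of the $k-1$ midpoints of the first. This gives $k'(k-1)$ theta factors, counted with multiplicity.

Let $\Pi_\lambda$ be the product of all these factors. Then $\phi_\lambda(f)/\Pi_\lambda$ is a section of a line bundle $\mathcal G_\lambda$ on $\prod_aS^{m_a}\mathcal E$.

We show that locally all sections of $\mathcal G_\lambda$ arise in this way. For a weight $r$ put
$$K_r=\frac{\prod_i\prod_{\alpha\ne\beta}\theta(x_{\alpha,i}-x_{\beta,i}-2\tau)}{\prod_{\text{edges }ij}\prod_{\alpha,\beta}\theta(x_{\alpha,i}-x_{\beta,j})}$$
(compare [2], formula (14)). It satisfies conditions 2 and 3. Let $r^1,r^2,\dots$ be the columns of $\lambda$. Consider $f=(g_1K_{r^1})*(g_2K_{r^2})*\cdots$, where the $g_s$ are local symmetric holomorphic sections with the required multipliers.

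A term of this product survives a substitution only if the number of the factor strictly increases along each string. Hence $\phi_{\lambda'}(f)=0$ unless $\lambda'$ is dominated by $\lambda$. For $\lambda'=\lambda$ exactly one term survives: the one in which the $s$-th point of every string lies in the $s$-th factor. Its theta factors telescope to a nonzero constant times $\Pi_\lambda$. So $\phi_\lambda(f)/\Pi_\lambda$ is proportional to the restriction of $g_1g_2\cdots$ along the map $\prod_aS^{m_a}\mathcal E\to\prod_s\mathcal E^{(r^s)}$. This map is a closed embedding, which proves the claim.

Thus the graded pieces of the filtration are the direct images of the $\mathcal G_\lambda$, and $\chi(\mathcal W_l)=\sum_\lambda\chi(\mathcal G_\lambda)$.

*Step 3: Euler characteristics.* For $a=(i,k)$ and $b=(j,k')$ put $C_{ab}=(\delta_i,\delta_j)\min(k,k')$. The inverse image of $\mathcal G_\lambda$ on the product of copies of $\mathcal E$ has the numerical class
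$$\sum_{\text{strings}}\nu_a[y=0]-\sum_{\text{pairs of strings}}C_{ab}[y=y'],\qquad\nu_{(i,k)}=kn_i.$$
Now allow arbitrary integers $\nu_a$, and let $\chi_m(\nu)$ be the Euler characteristic of such a line bundle. Bound the lengths $k$, so that there are finitely many indices $a$, and put $X_\nu=\sum_m\chi_m(\nu)t^m$.

For $\nu=0$ the bundle is invariant under translations, so $X_0=1$ as in the proof of Theorem 1. Let $\mathbf 1_a$ be a basis vector and $C_a$ a row of $C$. Restriction to the divisor where some string of type $a$ has $y=0$ gives
$$X_\nu-X_{\nu-\mathbf 1_a}=t_aX_{\nu-C_a}.\tag{15}$$

Put $(q)_m=\prod_a(1-q)\cdots(1-q^{m_a})$ and
$$F_\nu=\sum_m\frac{q^{\frac12mCm-\nu\cdot m}}{(q)_m}\,t^m.$$
A shift of the summation index gives
$$F_\nu-F_{\nu-\mathbf 1_a}=q^{C_{aa}/2-\nu_a}\,t_aF_{\nu-C_a}.$$
Compare this with (15) and use induction on $m$. We see that the coefficients of $F_\nu/F_0$ are Laurent polynomials in $q$, and that $F_\nu/F_0=X_\nu$ at $q=1$.

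Now let the bound on $k$ tend to infinity, and put $t_{(i,k)}=w_i^k$. Hua's formula [16, Theorem 4.9] states that
$$F_0=\operatorname{Exp}\Big(\frac q{1-q}\sum_{\gamma\in\Delta^+}A_\gamma(q^{-1})w^\gamma\Big),$$
where $\operatorname{Exp}$ is the plethystic exponential. For $\nu_{(i,k)}=kn_i$, the series $F_\nu$ is obtained from $F_0$ by the substitution $w_i\mapsto q^{-n_i}w_i$. Therefore
$$\frac{F_\nu}{F_0}=\operatorname{Exp}\Big(\sum_\gamma\frac{q(q^{-n(\gamma)}-1)}{1-q}A_\gamma(q^{-1})w^\gamma\Big).$$
At $q=1$ this is the required product. ∎

**Remark.** For a real root $A_\gamma=1$. For an imaginary root of an affine diagram with $h$ vertices $A_\gamma=q+h-1$. So for $\widehat{sl_h}$ with $h>2$ and $\tau$ of infinite order, Theorem 4 proves the formula stated without proof in [2, §5].
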